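\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}

\title[Large deviations of real polynomial singularities]{From typical to maximal topology: large deviations of real polynomial singularities}
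\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z_d\subset S^m$ be the set where the jet of a Kostlan map of degree $d$ belongs to a given closed, intrinsic, semialgebraic set. The generalized square root law of Lerario and Stecconi says that the expected total Betti number $\E b(Z_d)$ has order $d^{m/2}$. We show that $d^{-m/2}b(Z_d)$ converges to a constant $a>0$ and satisfies a large deviation principle for each parity of $d$. We also determine the order of the upper tail,
\[
\P\{b(Z_d)\ge s\,d^{m/2}\}=\exp\big(-\Theta(s^{1+2/m}d^{m/2})\big),\qquad a+\e\le s\le c_0d^{m/2},
\]
in the whole range from the typical order $d^{m/2}$ to the maximal order $d^m$. Every single normalized Betti number converges too, which answers a question of Wigman. Maximal hypersurfaces of $\R\mathrm P^m$ have probability at most $e^{-cd^{m+1}}$, where the known bound was $e^{-cd}$.
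\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Let $\psi=\psi_d\colon S^m\to\R^k$ be a map whose components are independent Kostlan polynomials of degree $d$. Throughout, $W\subset J^r(S^m,\R^k)$ is a closed semialgebraic set of codimension $1\le l\le m$ which is \emph{intrinsic}: it is given by the same conditions on the derivatives at every point and in every chart. We study the singularity
\[
Z=Z_d=(j^r\psi_d)^{-1}(W).
\]
Zero sets, critical sets and rank loci are of this form. Homology has coefficients in a fixed field. The symbol $b_*=\dim H_*$ stands either for one Betti number $b_i$ or for their sum $b$.

The main result on Kostlan maps in Stecconi's thesis \cite[Chapter 4]{St}, joint with Lerario \cite{LS}, is the pair of estimates
\begin{equation}\label{eq:old}
\E b(Z_d)=\Theta(d^{m/2}),\qquad b(Z_d)\le O(d^m)\ \text{ almost surely}.
\end{equation}
For zero sets the first one is due to Gayet and Welschinger \cite{GW2,GW3}. Two questions remain. Does $d^{-m/2}b_*(Z_d)$ have a limit? And how likely are the values between the two orders in \eqref{eq:old}? We answer both. The following condition is needed only for lower bounds, and the total Betti number always satisfies it.

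\begin{defi}
We say that $W$ has \emph{exact order $r$} if, at some smooth point of codimension $l$, one of its local equations has nonzero differential with respect to the derivatives of order $r$. We call $b_*$ \emph{admissible} if $b_*=b$, or $b_*=b_0$, or $b_*=b_i$ with $i\le m-l$ and $W$ of exact order $r$.
\end{defi}

\subsection{The exact square root law}
For the number of components of a hypersurface, the limit exists by the work of Nazarov and Sodin \cite{NS2}. Wigman \cite{Wi} treated the higher Betti numbers of the small components. He left the asymptotics of $\E b_i(Z_d)$ open, because giant components may carry a positive part of the homology.

\begin{thm}[Exact square root law]\label{thm:A}
There is a constant $a\ge0$, positive if $b_*$ is admissible, with the following properties.
\begin{enumerate}
\item For every $\e>0$ there is $c>0$ such that, for large $d$,
\begin{equation}\label{eq:conc}
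\P\{|d^{-m/2}b_*(Z_d)-a|\ge\e\}\le e^{-cd^{m/2}}.
\end{equation}
Moreover $d^{-m/2}b_*(Z_d)\to a$ almost surely and in every $L^p$, $p<\infty$.
\item As $d\to\infty$ with fixed parity, $d^{-m/2}b_*(Z_d)$ satisfies a large deviation principle with speed $d^{m/2}$. The rate function $I$ is convex, has compact sublevel sets and vanishes only at $a$. If $W=-W$, it is the same for both parities.
\end{enumerate}
\end{thm}

Formula \eqref{eq:a} expresses $a$ through the Bargmann--Fock field.

Exponential concentration was known for zeros in one variable \cite{BDFZ,ANW} and, at a lower speed, for nodal domains of spherical harmonics \cite{NS1}. For component counts of fields such as the Bargmann--Fock field there are stretched exponential bounds on the lower tail \cite{RV} and superpolynomial two-sided bounds \cite{Mc}. We know of no earlier large deviation principle for the Betti numbers of such random sets when $m\ge2$.

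\subsection{From the typical to the maximal topology}

\begin{thm}[Sharp upper tail]\label{thm:B}
For every $\e>0$ there is $c>0$ such that, for large $d$,
\begin{equation}\label{eq:up}
\P\{b_*(Z_d)\ge sd^{m/2}\}\le\exp(-c\,s^{1+2/m}d^{m/2})\qquad\text{for all }s\ge a+\e.
\end{equation}
If $b_*$ is admissible, there are $c_0,C>0$ such that, for large $d$,
\begin{equation}\label{eq:low}
\P\{b_*(Z_d)\ge sd^{m/2}\}\ge\exp(-C\,s^{1+2/m}d^{m/2})\qquad\text{for all }a\le s\le c_0d^{m/2}.
\end{equation}
\end{thm}

Thus, in the admissible case, $I$ is finite on $[a,\infty)$ and $I(s)=\Theta(s^{1+2/m})$ as $s\to\infty$. Also, \eqref{eq:low} shows that the order $d^m$ in \eqref{eq:old} is attained for every $W$. The choice $s=\alpha d^{m/2}$ gives the following.

\begin{cor}[Sharp rarefaction]\label{cor:C}
For every $\alpha>0$ there is $c>0$ with $\P\{b(Z_d)\ge\alpha d^m\}\le e^{-cd^{m+1}}$ for large $d$. For small $\alpha$ the exponent $m+1$ is optimal.
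\end{cor}

For a hypersurface, the Gysin sequence modulo $2$ gives $b(Z/\pm)\le(m+1)b(Z)$. Hence maximal hypersurfaces of $\R\mathrm P^m$ have probability at most $e^{-cd^{m+1}}$, and plane $M$-curves at most $e^{-cd^3}$. The rarefaction of maximal curves was discovered by Gayet and Welschinger \cite{GW1}. It was extended to hypersurfaces by Diatta and Lerario \cite{DL}, to singularities by Breiding, Keneshlou and Lerario \cite{BKL}, and to general ambient varieties by Ancona \cite{An}. The best bounds in these works have the form $e^{-cd}$.

We do not compute $a$ or $I$, and we do not treat deviations of size $o(d^{m/2})$.

\begin{remark}
Some hypothesis is necessary for lower bounds on $b_i$ with $i\ge1$, although \cite[Chapter 4]{St} states them for all $i\le m-l$. Take $m=2$, $k=3$ and $W=\{f_1=0,\ df_3^2\le df_1^2+df_2^2\}$, an inequality of quadratic forms. Here $l=1$. Almost surely $\{\psi_1=0\}$ is a union of circles along which $d\psi$ is injective. The maximum point of $\psi_2$ on such a circle is not in $Z_d$, so $b_1(Z_d)=0$. We therefore prove all lower bounds from scratch.
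\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:pre} collects preliminaries. Section \ref{sec:over} contains the main new estimate, on the probability of having many singular points. Finiteness of all moments of the number of zeros or critical points was proved in \cite{GS,AL}, but we need superexponential bounds. The low degree approximation of \cite{DL,BKL} shows that a map with too many singular points is almost degenerate somewhere. We show instead that it is almost degenerate at a fixed proportion of these points, and that they can be selected so that the costs multiply.

In Section \ref{sec:A} this estimate lets us cut $Z_d$ into pieces with negligible loss of homology, which leads to Theorem \ref{thm:A}. The distinction between stable and unstable pieces comes from \cite{NS1,NS2}, and approximate additivity of Betti numbers was used for random complexes in \cite{YSA}. Section \ref{sec:B} proves \eqref{eq:low} by a version of the barrier method of \cite{NS1,GW2} below the natural scale.

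\section{Preliminaries}\label{sec:pre}
We put $L=\sqrt d$ and assume $d$ large. The constants $c,C>0$ may change from line to line and never depend on $d$.

\subsection{Homogeneous polynomials}
Let $\cH_n=\mathrm{Sym}^n\R^{m+1}\subset(\R^{m+1})^{\otimes n}$ be the space of real forms of degree $n$, with the Bombieri norm $\|z^\alpha\|^2=\alpha!/n!$, and let $N_n\asymp n^m$ be its dimension. A Kostlan polynomial is a standard Gaussian vector of $\cH_n$. For $x\in S^m$ put $K_x(z)=x\cdot z$. Then $K_x^n=x^{\otimes n}$ and $\langle P,K_x^n\rangle=P(x)$. Multiplication $\cH_n\otimes\cH_{n'}\to\cH_{n+n'}$ is the orthogonal projection, so $\|PP'\|\le\|P\|\|P'\|$. Moreover $\|P\|^2=N_n\int|P(z)|^2dz$, where $dz$ is the invariant probability on the unit sphere of $\C^{m+1}$.

For complex unit vectors let $\theta(z,w)=\arccos|z\cdot\bar w|$ be the projective distance. A $\theta$-ball of radius $t$ has measure $\sin^{2m}t$, and $\cos\theta\le e^{-\theta^2/2}$. Hence, for $n\asymp d$ and $\nu\ge0$,
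\begin{equation}\label{eq:peak}
d^m\int e^{\nu L\theta(z,w)}\cos^n\theta(z,w)\,dz\le Ce^{C\nu^2}.
\end{equation}
Fix a maximal subset of $S^m$ that is $1/L$-separated for $\theta$. The $\theta$-balls of radius $1/L$ in $S^m$ around its points are called \emph{cells}. There are $\Theta(L^m)$ of them. The \emph{local norm} of $P$ at $x\in S^m$ is defined by
\[
[P]_x^2=d^m\int|P(z)|^2e^{-L\theta(z,x)}dz .
\]
It varies by a bounded factor on each cell, and $\E[P]_x^2\le C$ if $P$ is Kostlan.

For $u\in\R^m$ let $\Omega(u)$ be the skew-symmetric matrix with $\Omega(u)e_0=(0,u)$ and $\Omega(u)e_i=-u_ie_0$. For $x$ in the cap $S^+=\{x\in S^m:x_0>1/(m+2)\}$, the map $\varphi_x(u)=e^{\Omega(u)/L}x$ is a chart around $x$. Given an order $j$, let $Y_P(z)$ be the $j$-jet at $0$ of $u\mapsto P(e^{\Omega(u)/L}z)$. Its components are forms of the same degree as $P$, and $Y_{PP'}=Y_PY_{P'}$ in the algebra of jets.

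\begin{lemma}\label{lem:loc}
Fix $j$, and let $n\asymp d$ and $P\in\cH_n$.
\begin{enumerate}
\item[(a)] $|Y_P(z)|\le Ce^{CL\theta(z,x)}[P]_x$ for $x\in S^m$ and complex unit $z$. In particular $L^{-j}|\nabla^jP(x)|\le C[P]_x\le C\|P\|$ on $S^m$. This also holds for complex $P$.
\item[(b)] If $x\in S^+$, every jet $y$ equals $Y_{P'}(x)$ for some $P'\in\cH_n$ with $\|P'\|\le C|y|$.
\item[(c)] Let $w_x\ge0$ be weights on a finite subset of $S^m$, with total mass at most $B$ in each cell. Then, for forms $P_x$ of any common degree,
\[
\sum w_x[P]_x^2\le CB\|P\|^2,\qquad\Big\|\sum\sqrt{w_x}\,K_x^nP_x\Big\|^2\le CB\sum\|P_x\|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For unit $w$ we have $|P(w)|^2\le Cd^m\int_{\theta(\cdot,w)\le1/L}|P|^2$. Indeed we may take $w=e_0$, and the monomials are orthogonal on this ball. So $|P(w)|\le Ce^{L\theta(w,x)/2}[P]_x$. Let $z'=e^{\Omega(u)/L}z$ with $u\in\C^m$, $|u|\le1$. The function $\bar z\cdot\Omega(u)z$ is Lipschitz for $\theta$ and vanishes at $x$. Hence $|z'|^2=1+O(\theta(z,x)/L+1/d)$, while the direction of $z'$ is within $C/L$ of $z$. Thus $|P(z')|\le Ce^{CL\theta(z,x)}[P]_x$, and Cauchy's estimates in $u$ give the first claim. For the second, rotate $x$ to $e_0$, where $\varphi_x$ is the rescaled exponential chart.

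(b) For $x=e_0$, the forms $L^{|\alpha|}z_0^{n-|\alpha|}z_1^{\alpha_1}\cdots z_m^{\alpha_m}$, $|\alpha|\le j$, have bounded norms, and their jets form a bounded unitriangular matrix. In general $\varphi_x$ differs from a rotated copy of $\varphi_{e_0}$ by a change of variables whose jet is bounded together with its inverse.

(c) The first bound follows from $\sum w_xe^{-L\theta(z,x)}\le CB$. The left side of the second is at most
\[
\Big\|\sum\sqrt{w_x}\,K_x^n\otimes P_x\Big\|^2\le\sum_{x,x'}\sqrt{w_xw_{x'}}\,|x\cdot x'|^n\|P_x\|\|P_{x'}\|\le\sum_x\|P_x\|^2\sum_{x'}w_{x'}|x\cdot x'|^n,
\]
and the inner sum is at most $CB$.
\end{proof}

\subsection{Gaussian inequalities}
Let $\xi$ be a standard Gaussian vector. If $\mathsf q$ is a nonnegative quadratic form in $\xi$ with operator norm at most $\sigma$, computing $\E e^{\mathsf q/4\sigma}$ gives
\begin{equation}\label{eq:quad}
\P\{\mathsf q\ge t\}\le\exp\big((2\E\mathsf q-t)/4\sigma\big).
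\end{equation}
For symmetric convex sets $A,A'$ we have Royen's correlation inequality \cite{Ro} and the elementary shift inequality:
\begin{equation}\label{eq:gci}
\P\{\xi\in A\cap A'\}\ge\P\{\xi\in A\}\P\{\xi\in A'\},\qquad\P\{\xi\in P+A\}\ge e^{-\|P\|^2/2}\P\{\xi\in A\}.
\end{equation}

\subsection{Transversality and stratified Morse theory}
Let $J^r$ be the space of $r$-jets at $0$ of maps $\R^m\to\R^k$, with $J^{-1}=0$. We write $j^rf(u)\in J^r$ for the jet of $f(u+\cdot)$. In every chart $W$ is given by one set $W_0\subset J^r$, invariant under the linear action of the changes of variables. We put $Z(f)=(j^rf)^{-1}(W_0)$. The canonical Whitney stratification of $W_0$ \cite[Chapter I]{GWPL} is semialgebraic and has the same invariance, so it induces a stratification of $W$.

\begin{lemma}\label{lem:codim}
Let $T\subset J^r$ be a semialgebraic submanifold and $E\subset\R^m$ a linear subspace. Let $\Sigma_E(T)\subset J^{r+1}$ be the set of jets of maps $f$ such that $j^rf|_E$ is not transverse to $T$ at $0$. Then $\Sigma_E(T)$ has codimension at least $\dim E+1$.
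\end{lemma}

\begin{proof}
We argue by induction on $r$. If $T$ is partitioned into submanifolds $T_i$, then $\Sigma_E(T)\subset\bigcup\Sigma_E(T_i)$. So we may assume that $T$ projects submersively onto a submanifold $T'\subset J^{r-1}$. For a jet in $\Sigma_E(T)$, some conormal $\lambda\neq0$ of $T$ annihilates $d_0j^rf(E)$. The restriction of $\lambda$ to homogeneous maps of degree $r$ is a constant coefficient operator $\sigma(\partial)$, its \emph{symbol}.

If $\sigma=0$, then $r\ge1$ and $\lambda$ is conormal to $T'$. So the $r$-jet lies in $\Sigma_E(T')$, and the induction applies. If $\sigma\ne0$, then
\begin{equation}\label{eq:onto}
\sigma(\partial)\text{ sends the homogeneous maps of degree $r+j$ onto the forms of degree $j$},
\end{equation}
because its adjoint is multiplication by a nonzero polynomial. Hence, for each point of $T$ and each $\lambda$, the derivatives of order $r+1$ satisfy $\dim E$ independent equations. The conormal lines depend on $\operatorname{codim}T-1$ parameters, which gives codimension at least $\dim E+1$.
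\end{proof}

Let $\hat W_0$ be the set of $(r+1)$-jets of pairs $(f,G)$, with $G$ scalar, such that $j^rf(0)$ lies in a stratum of $W_0$ and $d_0G=\lambda\circ d_0j^rf$ for a conormal $\lambda$ of that stratum. Over a stratum of codimension $l'$, this confines $d_0G$ to a space of dimension at most $l'$. So $\hat W_0$ is semialgebraic of codimension at least $m$. When $j^r\psi\pitchfork W$, it describes in any chart the stratified critical points of $G|_Z$.

We use the following result of stratified Morse theory (\cite{GM}, and \cite[Section 4.2.1]{St} or \cite{LS} for the uniformity). If $j^r\psi\pitchfork W$ and $G|_Z$ is a stratified Morse function, then the homology of the Morse data at each critical point has dimension bounded in terms of $W$. Applying this to $G$ and $-G$, we get for every regular value $t$
\begin{equation}\label{eq:morse}
\dim H_*(Z,Z\cap\{G\le t\})+\dim H_*(Z\cap\{G\ge t\})\le C\,\#\big(\mathrm{Crit}(G|_Z)\cap\{G>t\}\big).
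\end{equation}
The hypotheses hold for almost every $(\psi,G)\in\cH_d^k\times\cH_{2d}$.

\section{Overcrowding of singular points}\label{sec:over}
Let $g$ be a Kostlan polynomial of degree $2d$, independent of $\psi$. Let $\phi\in\cH_{2d}$ be deterministic, with $|\phi|\le C$ on the complex unit sphere, and put $G=g+\phi$. If $U$ is a union of $|U|$ cells, let $\cN(U)$ be the number of critical points of $G|_Z$ in $U$.

\begin{thm}[Overcrowding]\label{thm:over}
For all integers $p\ge|U|\ge1$ and all $\Lambda\ge C$,
\[
\P\{\cN(U)\ge Cp\}\le e^{-c\Lambda p}+\Big(\frac{C\Lambda^C|U|}{p}\Big)^p\exp\big(-c\,p^{1+2/m}/d\big).
\]
\end{thm}

Take $U=S^m$, $\phi=0$, $p=\lfloor csL^m\rfloor$ and $\Lambda=s^{2/m}$. Since $b(Z)\le C\cN(S^m)$ by \eqref{eq:morse}, there is $s_0$ such that
\begin{equation}\label{eq:far}
\P\{b(Z_d)\ge sL^m\}\le\exp(-c\,s^{1+2/m}L^m)\qquad\text{for all }s\ge s_0.
\end{equation}

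Put $D=\lfloor d/(2r+4)\rfloor$. We measure the independence of points $\mathbf x=(x_1,\dots,x_p)$ by
\[
\eta_j=\dist\big(K_{x_j}^D,\spn\{K_{x_i}^D:i<j\}\big),\qquad\Delta(\mathbf x)=\prod_j\eta_j=\det\big((x_i\cdot x_j)^D\big)^{1/2}\le1 .
\]
Note that $\Delta$ is symmetric in the points.

\subsection{A doubling lemma}
The next lemma says that the error in approximating the kernels by a subspace can be raised to any fixed power, at the price of a constant factor in the dimension. Its proof uses the partial trace of the symmetric projector, as in the quantum de Finetti theorems \cite{CKMR}.

\begin{lemma}[Doubling]\label{lem:doub}
Let $V\subset\cH_D$ be a subspace, $A\ge1$ an integer and $n\ge AD$. There is a subspace $V'\subset\cH_n$ with $\dim V'\le2A(N_n/N_D)\dim V$ such that
\[
\dist(K_x^n,V')^2\le2\dist(K_x^D,V)^{2A}\qquad\text{for all }x\in S^m.
\]
\end{lemma}

\begin{proof}
View $\cH_n$ inside $\cH_D^{\otimes A}\otimes\cH_{n-AD}$, and let $\Pi$ be the orthogonal projection onto it. Let $\pi_j$ be the projection onto $V$ acting on the $j$-th factor. On $\cH_n$ define
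\[
T=\Pi\Big(1-\prod_{j=1}^A(1-\pi_j)\Big)\Pi,\qquad 0\le T\le1 .
\]
The partial trace of $\Pi$ over all factors but the $j$-th commutes, after complexification, with the irreducible action of $U(m+1)$. So it is the scalar $N_n/N_D$. Since $1-\prod(1-\pi_j)\le\sum\pi_j$, we get $\operatorname{tr}T\le A(N_n/N_D)\dim V$. Let $V'$ be spanned by the eigenvectors of $T$ with eigenvalue at least $1/2$. Then $\dim V'\le2\operatorname{tr}T$. As $K_x^n$ is a pure tensor,
\[
\tfrac12\dist(K_x^n,V')^2\le\langle(1-T)K_x^n,K_x^n\rangle=\dist(K_x^D,V)^{2A}.\qedhere
\]
\end{proof}

\begin{lemma}[Selection]\label{lem:sel}
Let $n\asymp d$ and let $A\ge1$ be an integer. Let $X\subset S^+$ be finite, and suppose that
\[
\kappa(x)=\dist\big(K_x^n,\spn\{K_{x'}^n:x'\in X,\ x'\ne x\}\big)
\]
is positive on $X$. If $\#X\ge C_Ap$, there is $\mathbf x\in X^p$ with $\prod_j\kappa(x_j)\le C_A^p\Delta(\mathbf x)^A$.
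\end{lemma}

\begin{proof}
Put $A'=(m+1)A$ and $n'=n+A'd$. Choose unit vectors $B_x\in\cH_n$ with $B_x(x)=\kappa(x)$ that vanish on the rest of $X$. Let $\tilde B_x=\kappa(x)^{m/2}K_x^{A'd}B_x$. Since $\kappa(x)\le\sqrt n\,\theta(x,x')$ for $x'\ne x$, the balls of radii $c\kappa(x)/L$ around the points of $X$ are disjoint. So the weights $\kappa^m$ have bounded mass in each cell. Lemma \ref{lem:loc}(c) and duality give
\begin{equation}\label{eq:bessel}
\sum_{x\in X}\langle\tilde B_x,v\rangle^2\le C_0\|v\|^2\qquad(v\in\cH_{n'}).
\end{equation}

Fix $\delta=(4C_0)^{-1/2}$. For a subspace $V\subset\cH_D$ let
\[
X_V=\{x\in X:\dist(K_x^D,V)^{A'}\le\delta\,\kappa(x)^{1+m/2}\}.
\]
We claim that $\#X_V\le C_A\dim V$. Take $V'\subset\cH_{n'}$ from Lemma \ref{lem:doub} with exponent $A'$, and let $\pi'$ be the projection onto it. The matrix
\[
\Big(\kappa(x')^{-1-m/2}\langle\tilde B_x,\pi'K_{x'}^{n'}\rangle\Big)_{x,x'\in X_V}
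\]
has rank at most $\dim V'$. Without $\pi'$ it would be the identity. By \eqref{eq:bessel}, each column of the difference has squared norm at most $2\delta^2C_0=1/2$. On the other hand, the squared Hilbert--Schmidt distance of a matrix from the identity is at least the dimension of its kernel. So $\#X_V-\dim V'\le\#X_V/2$, which proves the claim.

Now choose successively $x_j\notin X_V$, where $V=\spn\{K_{x_i}^D:i<j\}$. Then $\eta_j^{A'}>\delta\kappa(x_j)^{m+1}$, and we multiply these inequalities.
\end{proof}

The number $\kappa(x)$ controls the degeneracy of a zero. The tool is the classical Bezoutian determinant.

\begin{lemma}\label{lem:bez}
Let $F\in\cH_n^m$ with $n\asymp d$. Suppose that $F(x)=0$ for some $x\in S^m$, and that $|F(z)|\le Be^{CL\theta(z,x)}$ for complex unit $z$. Then there is a form of degree $m(n+d-1)$ and norm at most $C(LB)^m$ which equals $\pm\det d_x(F|_{S^m})$ at $x$ and vanishes at all zeros of $F$ in $S^m\setminus\{\pm x\}$.
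\end{lemma}

\begin{proof}
We may assume $x=e_0$. By \eqref{eq:peak}, $\|z_0^dF_i\|\le CB$. Distribute the monomials so as to write $z_0^dF_i=\sum_{j=1}^mz_jF_{ij}$. Dividing a monomial by one of its variables multiplies its norm by at most $\sqrt{n+d}$, so $\|F_{ij}\|\le CLB$. The required form is $\det(F_{ij})$. Indeed $F_{ij}(e_0)=\partial_jF_i(e_0)$, and at another zero $x'$ the matrix $(F_{ij}(x'))$ annihilates $(x'_1,\dots,x'_m)\neq0$.
\end{proof}

\subsection{Gram determinants}
In the rest of this section $Y=(Y_\psi,Y_G)$ denotes the jet of order $r+1$, and $M(x)=1+[\psi]_x+[g]_x$.

\begin{lemma}\label{lem:gram}
Let $\mathbf x\in(U\cap S^+)^p$ with $\Delta=\Delta(\mathbf x)>0$.
\begin{enumerate}
\item[(a)] The vector $(Y(x_1),\dots,Y(x_p))$ has a density $\rho_{\mathbf x}\le C^p\Delta^{-C_1}$.
\item[(b)] If $\sum_vM(v)^2\le\Lambda p$, where $v$ runs over the centres of the cells of $U$, then $\prod_jM(x_j)^2\le(C\Lambda)^p\Delta^{-m-1}$.
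\item[(c)] $\Delta\le C^p\exp(-c\,p^{1+2/m}/d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $B\in\cH_D$ be a unit vector that vanishes at $x_1,\dots,x_{j-1}$ and has $B(x_j)=\eta_j$. The jet $Y_B(x_j)$ is bounded, so its inverse has norm at most $C\eta_j^{-C}$. By Lemma \ref{lem:loc}(b), every unit jet at $x_j$ is the jet of a form $B^{r+2}P$, of degree $d$ or $2d$ as we wish, with norm at most $C\eta_j^{-C}$. This form has zero jet at the earlier points. Hence the conditional covariance of $Y(x_j)$ given the earlier jets is at least $c\eta_j^{C}$ times the identity. Multiply the bounds on the conditional densities.

(b) We have $\eta_j\le CL\theta(x_j,x_i)$ for $i<j$. So a cell contains at most $C2^{mt}$ points with $\eta_j\ge2^{-t}$, and the sum of $\eta_j^{m+1}$ over a cell is bounded. Thus $\sum_jM(x_j)^2\eta_j^{m+1}\le C\Lambda p$. Conclude by the inequality of arithmetic and geometric means.

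(c) We may assume $p\ge L^m$. We use the harmonic decomposition of $\cH_D$, as in \cite{DL}. The kernel $(x\cdot y)^D$ acts on spherical harmonics of degree $\ell\le D$, $\ell\equiv D\bmod2$, by a scalar $\lambda_\ell\le CD^{-m/2}$. The Funk--Hecke formula gives
\[
\lambda_{\ell+2}/\lambda_\ell=(D-\ell)/(D+\ell+m+1)\le e^{-\ell/D}.
\]
Let $V$ be the sum of the harmonic components of degree at most $n=cp^{1/m}$, with $c$ so small that $\dim V\le p/2$. Then
\[
\dist(K_x^D,V)^2\le C\sum_{\ell>n}\ell^{m-1}\lambda_\ell\le\omega:=Ce^{-cn^2/d}.
\]
So the Gram matrix of the $K^D_{x_j}$ is a sum of two nonnegative matrices, one of rank at most $p/2$ and one of trace at most $p\omega$. Its $\lceil p/2\rceil$ smallest eigenvalues sum to at most $p\omega$, and all eigenvalues sum to $p$. Hence $\Delta^2\le e^p(2\omega)^{\lceil p/2\rceil}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:over}}
\emph{Reduction to a square system.} Let $\mathcal V$ be the Zariski closure of the union of $\hat W_0$ and its image under $(y_\psi,y_G)\mapsto(-y_\psi,y_G)$. It has codimension at least $m$, and its ideal has generators that are even or odd in $y_\psi$. Replace each odd generator by its products with the coordinates of $y_\psi$. This does not change the span of the differentials on $\mathcal V\setminus\{y_\psi=0\}$, and $\{y_\psi=0\}$ has codimension greater than $m$. So, up to a set of codimension greater than $m$, $\hat W_0$ is covered by finitely many manifolds
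\[
\cR=\{\Phi=0,\ J\Phi>0\},\qquad J\Phi=\det(d\Phi\,d\Phi^T)^{1/2},
\]
where $\Phi$ is a polynomial map to $\R^m$, even in $y_\psi$. On $S^+$ the field $Y$ is nondegenerate. So almost surely it misses the exceptional set and is transverse to $\cR$. Finitely many rotated copies of $S^+$ cover the sphere. It therefore suffices to fix $\Phi$ and bound $\P\{\#X\ge Cp\}$, where
\[
X=\{x\in U\cap S^+:Y(x)\in\cR\}.
\]

\emph{Degeneracy.} Every monomial of $\Phi(Y)$ is a form of even degree. Multiplying by powers of $z\cdot z$, we obtain $F\in\cH_{2d\deg\Phi}^m$ equal to $\Phi(Y)$ on $S^m$. The points of $X$ are nondegenerate zeros of $F$, so $X$ is finite. By Lemma \ref{lem:loc}(a), and since $|z\cdot z|\le1$, we have $|F(z)|\le CM(x)^Ce^{CL\theta(z,x)}$. Define $\kappa$ as in Lemma \ref{lem:sel}, in the degree provided by Lemma \ref{lem:bez}. The latter lemma gives
\[
0<L^{-m}|\det d_xF|\le CM(x)^C\kappa(x)\qquad(x\in X).
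\]
The Jacobian of the component of $d_xY$ normal to $\cR$ is $L^m\cJ(x)$, where
\[
\cJ(x)=L^{-m}|\det d_xF|/J\Phi(Y(x)).
\]
Lemma \ref{lem:loc}(a) gives $\cJ(x)\le CM(x)^m$ and $|Y(x)|\le CM(x)$. By Lemma \ref{lem:int} there is $\gamma\in(0,1]$ such that $w(y)=J\Phi(y)^{-\gamma}(1+|y|)^{-C}$ is integrable on $\cR$. Writing $\cJ=\cJ^{1-\gamma}\cJ^\gamma$, we find
\begin{equation}\label{eq:J}
\cJ(x)\le CM(x)^{2C_2}\kappa(x)^\gamma\,w(Y(x))\qquad(x\in X).
\end{equation}

\emph{Counting.} By \eqref{eq:quad} and Lemma \ref{lem:loc}(c), the event $\mathcal E=\{\sum_vM(v)^2\le\Lambda p\}$ fails with probability at most $e^{-c\Lambda p}$. Fix an integer $A$ with $\gamma A\ge C_2(m+1)+C_1+1$. Suppose that $\mathcal E$ holds and $\#X\ge C_Ap$. Lemma \ref{lem:sel}, Lemma \ref{lem:gram}(b) and \eqref{eq:J} give a tuple of distinct points with
\[
\prod_j\frac{\cJ(x_j)}{w(Y(x_j))}\le(C\Lambda^{C_2})^p\Delta(\mathbf x)^{C_1+1}.
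\]
All its permutations satisfy the same inequality, so
\[
\mathcal S:=\sum_{\mathbf x\in X^p}\Delta(\mathbf x)^{C_1+1}\prod_j\frac{w(Y(x_j))}{\cJ(x_j)}\ \ge\ p!\,(C\Lambda^{C_2})^{-p}.
\]

We now use the weighted Kac--Rice formula for transverse intersections \cite[Chapter 3]{St}, which here is just the coarea formula in the space of coefficients. It says the following. Sum a function $h(\mathbf x,\mathbf y)\ge0$, divided by the normal Jacobian, over the transverse intersections of a nondegenerate Gaussian field with a submanifold. Then the expectation is at most the integral of $h(\mathbf x,\mathbf y)\rho_{\mathbf x}(\mathbf y)$ over the domain times the submanifold. We apply it to the field $(Y(x_j))_j$ on $\{\Delta>0\}$ and to $\cR^p$. By Lemma \ref{lem:gram}(a),
\[
\E\mathcal S\le L^{mp}\int_{(U\cap S^+)^p}\Delta(\mathbf x)^{C_1+1}\int_{\cR^p}\prod_jw(y_j)\,\rho_{\mathbf x}(\mathbf y)\,d\mathbf y\,d\mathbf x\le(C|U|)^p\sup\Delta .
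\]
Markov's inequality and Lemma \ref{lem:gram}(c) finish the proof.\qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{Cutting the singularity}
For a closed set $A\subset S^m$ put
\[
\beta(A)=\rank\big(H_*(Z\cap A)\to H_*(Z,Z\setminus\operatorname{int}A)\big).
\]
The map factors through $H_*(Z)$, so $\beta(A)\le b_*(Z)$. This number also counts cycles that lie on components leaving $A$.

\begin{prop}\label{prop:cut}
For all $\e,\Gamma>0$ there is $\delta>0$ such that the following holds for large $d$. If $A=-A$ is closed and the $1/L$-neighbourhood of its complement has volume at most $\delta$, then
\[
\P\{b_*(Z)-\beta(A)>\e L^m\}\le e^{-\Gamma L^m}.
\]
\end{prop}

\begin{proof}
Choose a constant $h$ such that $|g|\le h$ on any given cell with probability at least $1/2$. By \eqref{eq:gci}, the event $\mathcal G=\{|g|\le h\text{ on }S^m\}$ has probability at least $e^{-CL^m}$.

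Let $T=S^m\setminus\operatorname{int}A$. Let $\chi$ equal $h+2$ on the $C_0/L$-neighbourhood of $T$ and $-h-2$ elsewhere. Put
\[
\phi(z)=\int_{S^m}\chi(y)(y\cdot z)^{2d}dy\Big/\int_{S^m}y_0^{2d}dy .
\]
The denominator has order $L^{-m}$, and the real points with $\theta(y,z)\le t$ have volume $O(t^m)$. So $|\phi|\le C$ on the complex unit sphere. If $C_0$ is a large constant, then $\phi\ge h+1$ on $T$, and $\phi\le-h-1$ outside the $2C_0/L$-neighbourhood of $T$. This neighbourhood lies in a union $U$ of at most $C\delta L^m$ cells.

On $\mathcal G$, choose a regular value $t\in(-1,1)$ of $G|_Z$, where $G=g+\phi$. Put $Z^-=Z\cap\{G\le t\}$ and $Z^+=Z\cap\{G\ge t\}$. Then $Z^-\subset A$ and $Z\cap T\subset Z^+\subset U$. So the composition
\[
H_*(Z^-)\to H_*(Z)\to H_*(Z,Z^+)
\]
factors through the map defining $\beta(A)$. By \eqref{eq:morse}, the cokernel of the first arrow and the kernel of the second have total dimension at most $C\cN(U)$. Hence $b_*(Z)-\beta(A)\le C\cN(U)$ on $\mathcal G$. The left side is independent of $g$, so
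\[
\P\{b_*(Z)-\beta(A)>\e L^m\}\le e^{CL^m}\,\P\{\cN(U)\ge c\e L^m\}.
\]
Apply Theorem \ref{thm:over} with $p\asymp\e L^m$, choosing first $\Lambda$ large and then $\delta$ small.
\end{proof}

\subsection{Approximation by independent sums}
Let $\alpha_d(u)=(1,u/L)/\sqrt{1+|u|^2/d}$. By \cite[Section 4.3]{St}, $\psi_d\circ\alpha_d$ converges in law in $\mathcal C^\infty(\R^m,\R^k)$ to the stationary Bargmann--Fock field $X_\infty$. Its components are independent with covariance $e^{-|u-v|^2/2}$, and it has full support. For $Q=[0,R]^m$ and a smooth map $f$ on $Q$, put
\[
\beta_R(f)=\rank\big(H_*(Z(f)\cap Q)\to H_*(Z(f)\cap Q,Z(f)\cap\partial Q)\big).
\]
A \emph{cube} in $S^m$ is a rotated image under $\alpha_d$ of a translate of $Q$. If $A$ is a disjoint union of cubes, excision for semialgebraic sets shows that $\beta(A)$ is the sum of $\beta_R$ over the pull-backs of $\psi$.

For a closed face $F$ of $Q$, including $Q$ itself, let $\Sigma_F$ be the union of the sets $\pm\Sigma_E(T)$, where $E$ is the direction of $F$ and $T$ runs over the strata of $W_0$. By Lemma \ref{lem:codim} it has codimension greater than $\dim F$. We use the maximum norm on jets. Call $f$ \emph{$\tau$-regular} if $\dist(j^{r+1}f(u),\Sigma_F)\ge\tau$ for all $F$ and all $u\in F$. In the open $\mathcal C^{r+1}$-ball of radius $\tau$ around such an $f$, all $r$-jets are transverse to $W_0$ along all faces. By Thom's first isotopy lemma, $\beta_R$ is constant on this ball. Almost surely $X_\infty$ is $\tau$-regular for some $\tau>0$.

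\begin{prop}\label{prop:iid}
Let $\e,\Gamma>0$ and let $R$ be large enough. One can couple $\psi_d$ with a sum $S_d$ of $n_d$ independent identically distributed variables so that, for large $d$,
\[
\P\{|b_*(Z_d)-S_d|>2\e L^m\}\le4e^{-\Gamma L^m}.
\]
The ratio $n_d/L^m$ converges. The summands are bounded uniformly in $d$ and converge in law along each parity, to the same limit if $W=-W$. Finally, $\E S_d/L^m$ has a limit as $d\to\infty$, which is at most $\vol(S^m)R^{-m}\E\beta_R(X_\infty)$.
\end{prop}

\begin{proof}
We choose parameters in the order $R_0,R,M,\tau,R_1,n$, and then let $d\to\infty$.

\emph{Step 1: the cubes.} A \emph{block} is a rotated copy of $\alpha_d([0,n(R+R_0)]^m)$. It contains $n^m$ cubes, the images of $Q+(R+R_0)v$ for $v\in\{0,\dots,n-1\}^m$. Divide most of an open hemisphere into finitely many almost flat pieces and use a cubic grid in each. This gives $n_d$ blocks at mutual $\theta$-distance at least $R_1/L$, where $R_1\ge R_0$, with $n_d/L^m$ convergent. If $n$ is large, these blocks and their antipodes cover as large a fraction of the sphere as we wish. Let $f_j\colon Q\to\R^k$ be the pull-backs of $\psi$ to the cubes in the $n_d$ blocks. The antipodal cubes carry $(-1)^df_j$. As $d\to\infty$ the charts approach rescaled isometries, so the constants below do not depend on $n$ or $R_1$.

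Represent each component of $\psi$ as
\begin{equation}\label{eq:wn}
\sqrt{N_d}\ \mathrm{Re}\int(x\cdot z)^d\,\omega(dz),
\end{equation}
where the real and imaginary parts of $\omega$ are independent white noises on the complex unit sphere. Lemma \ref{lem:loc}(a) and \eqref{eq:peak} give
\begin{equation}\label{eq:ker}
L^{-i}|\nabla_x^i(x\cdot z)^d|\le C_ie^{-L\theta(x,z)/2}.
\end{equation}
So the rescaled derivatives of $\psi$ at $x$ and $y$ have covariance at most $Ce^{-L\theta(x,y)/4}$. The jet at one point is uniformly nondegenerate. By diagonal dominance we can fix $R_0$ so that, for every choice of one point $u_j\in Q$ per cube, the covariance of $(j^{r+1}f_j(u_j))_j$ is at least $c$ times the identity.

There are at most $e^{CL^m}$ subfamilies of cubes. Apply Proposition \ref{prop:cut} with $\Gamma+C$ and take a union bound. We find $\delta'>0$ such that, for $R$ and $n$ large and outside probability $e^{-\Gamma L^m}$,
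\begin{equation}\label{eq:sub}
b_*(Z)-\beta(A)\le\e L^m
\end{equation}
whenever $A$ consists of a fraction at least $1-2\delta'$ of the cubes, together with their antipodes.

\emph{Step 2: few cubes are unstable.} By Lemma \ref{lem:loc} and \eqref{eq:quad}, $\sum_j\|f_j\|_{\mathcal C^{r+2}}^2\le C(1+\Gamma)L^m$ outside probability $e^{-\Gamma L^m}$. For $M$ large, at most a fraction $\delta'$ of the cubes then has $\|f_j\|_{\mathcal C^{r+2}}>M$.

Suppose that $\|f_j\|_{\mathcal C^{r+2}}\le M$ and $f_j$ is not $\tau$-regular. Then, at some point of a $\tau$-net of some face $F$, its jet has norm at most $M$ and is within $CM\tau$ of $\Sigma_F$. The net has $O(\tau^{-\dim F})$ points, and these jets fill a volume $O(\tau^{\dim F+1})$. By Step 1, this happens in $p$ given cubes with probability at most $(C_{R,M}\tau)^p$. So for small $\tau$ it happens in at most a fraction $\delta'$ of the cubes, outside probability $e^{-\Gamma L^m}$.

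\emph{Step 3: a Lipschitz functional.} Let $\cO$ be the set of $\tau$-regular maps with $\mathcal C^{r+2}$-norm at most $M$. It is precompact in $\mathcal C^{r+1}$, so $\beta_R$ is bounded on it. Therefore
\[
\tilde\beta(f)=\beta_R(f)\big(1-2\dist_{\mathcal C^{r+1}}(f,\cO)/\tau\big)_+
\]
is bounded and Lipschitz for the $\mathcal C^{r+1}$-norm. Put $S'=\sum_j\big(\tilde\beta(f_j)+\tilde\beta((-1)^df_j)\big)$. Let $A$ consist of the cubes with $f_j\in\cO$ and their antipodes. Since $\cO=-\cO$ and $\tilde\beta\le\beta_R$ with equality on $\cO$, we have $\beta(A)\le S'\le b_*(Z)$. By \eqref{eq:sub} and Step 2, $|b_*(Z)-S'|\le\e L^m$ outside probability $3e^{-\Gamma L^m}$.

\emph{Step 4: independence.} The open $\theta$-neighbourhoods of radius $R_1/2L$ of the blocks, in the complex sphere, are disjoint. For each block, resample $\omega$ in \eqref{eq:wn} outside its neighbourhood, independently for different blocks. This produces $n_d$ independent Kostlan maps. Let $\hat f_j$ be the pull-back to the $j$-th cube of the map attached to its block. Define $S_d$ as $S'$, with $\hat f_j$ in place of $f_j$.

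By \eqref{eq:ker}, the derivatives of order at most $r+m+2$ of the differences $f_j-\hat f_j$, at points corresponding to $x,y\in S^m$, have covariance at most
\[
Cd^m\int_{\theta(x,z)\ge R_1/2L}e^{-L\theta(x,z)/2-L\theta(y,z)/2}dz\le Ce^{-cR_1}e^{-L\theta(x,y)/4}.
\]
By Schur's test, the Sobolev quadratic form $\mathsf q=\sum_j\|f_j-\hat f_j\|^2_{H^{r+m+2}(Q)}$ has operator norm at most $Ce^{-cR_1}$. Its mean is at most $Ce^{-cR_1}L^m$. By \eqref{eq:quad}, $\mathsf q\le C(1+\Gamma)e^{-cR_1}L^m$ outside probability $e^{-\Gamma L^m}$. The Sobolev and Cauchy--Schwarz inequalities give $|S'-S_d|\le C_{R,M,\tau}(L^m\mathsf q)^{1/2}$. This is at most $\e L^m$ if $R_1$ is large.

The contribution of a block to $S_d$ is a bounded continuous function of a copy of $\psi_d\circ\alpha_d$, and this function depends only on the parity of $d$. If $W=-W$, then $\tilde\beta$ is even. The remaining assertions follow, since $X_\infty$ is stationary and symmetric and $\tilde\beta\le\beta_R$.
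\end{proof}

\subsection{Conclusion}
Put $B_d=b_*(Z_d)/L^m$. Apply Proposition \ref{prop:iid} with $\e=1/j$ and $\Gamma=j$, call the sums $S_d^{(j)}$, and let $\mu_j=\lim_d\E S_d^{(j)}/L^m$. Hoeffding's inequality gives $\P\{|B_d-\mu_j|>3/j\}\le e^{-c_jL^m}$ for large $d$. So $(\mu_j)$ is a Cauchy sequence, and its limit $a$ satisfies \eqref{eq:conc}. Almost sure convergence, for any coupling of the degrees, follows from the Borel--Cantelli lemma. Convergence in $L^p$ follows from \eqref{eq:far}.

Fix the parity of $d$, which is unnecessary if $W=-W$. The normalized logarithmic moment generating functions of $S_d^{(j)}$ converge to a finite smooth function. By the G\"artner--Ellis theorem, $S_d^{(j)}/L^m$ satisfies a large deviation principle with a convex rate function $I_j$. These variables are exponentially good approximations of $B_d$. By \cite[Theorem 4.2.16]{DZ}, $B_d$ then satisfies a weak large deviation principle with rate
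\[
I(s)=\sup_{\rho>0}\ \liminf_{j\to\infty}\ \inf_{|s'-s|<\rho}I_j(s').
\]
Estimate \eqref{eq:far} gives exponential tightness. So the full principle holds and $I$ has compact sublevel sets. By \eqref{eq:conc}, its only zero is $a$.

The rate function is unique, so the same formula holds along every subsequence of $j$. Given $s$ and $t$, we can therefore pass to a subsequence and find $s_j\to s$ and $t_j\to t$ with $I_j(s_j)\to I(s)$ and $I_j(t_j)\to I(t)$. For $\lambda\in(0,1)$ we get
\[
I(\lambda s+(1-\lambda)t)\le\liminf_jI_j(\lambda s_j+(1-\lambda)t_j)\le\lambda I(s)+(1-\lambda)I(t),
\]
so $I$ is convex.

Finally,
\begin{equation}\label{eq:a}
\frac a{\vol(S^m)}=\lim_{R\to\infty}\frac{\E\beta_R(X_\infty)}{R^m}=\sup_{R>0}\frac{\E\beta_R(X_\infty)}{R^m}.
\end{equation}
Indeed, Proposition \ref{prop:iid} bounds the left side by the lower limit. For fixed $R$, the sphere contains $(1-o(1))\vol(S^m)(L/R)^m$ disjoint rotated copies of $\alpha_d(Q)$. Since $\beta(A)\le b_*(Z)$ and $\beta_R$ is almost surely continuous at $X_\infty$, Fatou's lemma bounds the left side from below by the supremum.

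If $b_*$ is admissible, Lemma \ref{lem:model} below shows that $\beta_3\ge1$ on a nonempty open set of maps. As $X_\infty$ has full support, \eqref{eq:a} gives $a>0$.\qed

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}
The upper bound \eqref{eq:up} is \eqref{eq:far} for $s\ge s_0$, and follows from \eqref{eq:conc} for $a+\e\le s\le s_0$. For the lower bound we plant a small copy of a local model at each point of a fine grid.

\subsection{Local models}
Let $\D\subset\R^m$ be the closed unit disk.

\begin{lemma}\label{lem:model}
Let $b_*$ be admissible. There are $\bar y\in\R^k$, an integer $q>r$ and, for small $\lambda>0$, polynomial maps $f_\lambda=\bar y+O(\lambda)$ of degree at most $q$ with the following property. If $f$ is smooth and $\|f-f_\lambda\|_{\mathcal C^{r+1}(\D)}\le\lambda^q$, then $Z(f)\cap\partial\D=\emptyset$ and $b_*(Z(f)\cap\D)\ge1$.
\end{lemma}

\begin{proof}
Since $W$ is intrinsic, we may test the condition $j^rf\in W_0$ after any linear change of variable.

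\emph{Case $b_*=b_0$ or $b$.} By Lemma \ref{lem:codim} and $l\le m$, there is a polynomial map $f_*$ whose jet meets $W_0$ transversally at $u=0$, in a smooth point of codimension $l$. Let $h$ be a polynomial map whose $r$-jet at $0$ is not tangent to $W_0$ there. Put
\[
f_\lambda(u)=f_*(\lambda^2u)+\lambda\chi(u)h(\lambda^2u),\qquad\chi(u)=1-(1-|u|^{2r+4})^{r+1}.
\]
We work in the variable $v=\lambda^2u$. On $|v|=\lambda^2$ the $r$-jet of $f_\lambda$ is that of $f_*+\lambda h$, which has distance at least $c\lambda$ from $W_0$. On $|v|\le\lambda^4$ the second term is $O(\lambda^5)$ in $\mathcal C^{r+1}$. For large $q$, the difference $f-f_\lambda$ is also $O(\lambda^5)$ in $\mathcal C^{r+1}$ on $|v|\le\lambda^2$. So $Z(f)$ misses $\partial\D$, and the transverse intersection persists in $|v|\le\lambda^4$.

\emph{Case $b_*=b_i$, with $W$ of exact order $r$.} We can choose the smooth point $w\in W_0$ in the definition of exact order so that $W_0\to J^{r-1}$ has constant rank near $w$. The local image $T'$ has codimension $l'<l$. By Lemma \ref{lem:codim} we may also assume $w\notin\Sigma_{\R^m}(T')$. Take regular local equations $\Phi_1,\dots,\Phi_l$ of $W_0$ such that the first $l'$ define $T'$, and write $F_s(f)=\Phi_s(j^rf)$. The symbols $\sigma_s$ of $d_w\Phi_s$ vanish for $s\le l'$ and are independent for $s>l'$. If $j^rf(0)=w$, then $d_0F_1,\dots,d_0F_{l'}$ are independent. Moreover, adding to $f$ a homogeneous map $h$ of degree $r+j$, $j\ge1$, changes $F_s$ by $\sigma_s(\partial)h+O(|u|^{j+1})$.

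The maps $v\xi^r$, with $v\in\R^k$ and $\xi$ linear, span the homogeneous maps of degree $r$. So for generic $(v_t,\xi_t)$, $l'<t\le l$, the matrix $(\sigma_s(\partial)(v_t\xi_t^r))_{s,t>l'}$ is invertible, and $d_0F_1,\dots,d_0F_{l'},\xi_{l'+1},\dots,\xi_l$ are independent. After recombining the equations, this matrix is the identity.

Start from the polynomial map with jet $w$ and modify it three times. First use \eqref{eq:onto} to arrange $d_0F_l=0$. Next add a large multiple of $\sum_{l'<t<l}v_t\xi_t^{r+1}$. This preserves $d_0F_l=0$ and makes $d_0F_1,\dots,d_0F_{l-1}$ independent. Last, use \eqref{eq:onto} in degrees $r+2,\dots,r+6$ to arrange $F_l=O(|u|^7)$. Call the result $f_*$.

Choose linear coordinates $u=(u',u'',u''')\in\R^{l-1}\times\R^{i+1}\times\R^{m-l-i}$ with $u'=(d_0F_s)_{s<l}$, and put
\[
\vartheta(u)=(|u''|^2-\tfrac14)^2+|u'''|^2-\tfrac1{64}.
\]
The equations $u'=0$, $\vartheta=0$ are regular and define $S^i\times S^{m-l-i}\subset\operatorname{int}\D$. On polynomial maps of degree at most $r+6$, the map $f\mapsto j^6_0F_l(f)$ is a submersion at $f_*$, by \eqref{eq:onto} and triangularity. So there are $f^\lambda=f_*+O(\lambda^2)$ with $F_l(f^\lambda)(u)=\lambda^6\vartheta(u/\lambda)+O(|u|^7)$. Put $f_\lambda(u)=f^\lambda(\lambda u)$ and $q=r+8$. For $f$ as in the statement and $\tilde f=f(\cdot/\lambda)$,
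\[
\big(\lambda^{-1}F_1(\tilde f),\dots,\lambda^{-1}F_{l-1}(\tilde f),\lambda^{-6}F_l(\tilde f)\big)(\lambda u)=(u',\vartheta(u))+O(\lambda)\quad\text{in }\mathcal C^1(\D).
\]
Hence $Z(f)\cap\D$ is a copy of $S^i\times S^{m-l-i}$ in the interior of $\D$.
\end{proof}

\subsection{Interpolation on a fine grid}

\begin{lemma}\label{lem:interp}
Fix $j$ and let $1\le\nu\le cL$. There is a $c/(\nu L)$-separated set $X\subset S^+$ with $\#X\ge(\nu L/4)^m$ such that, for all $j$-jets $(y_x)_{x\in X}$, some $P\in\cH_d$ satisfies $Y_P(x)=y_x$ on $X$ and $\|P\|^2\le e^{C_3\nu^2}\sum|y_x|^2$.
\end{lemma}

\begin{proof}
Let $n=\lceil\nu L\rceil$. Let $X$ be the set of $x\in S^m$ with $x_0>0$ and $\arg(x_0+\mathrm ix_s)\in\frac\pi n\mathbb Z\cap[0,\frac\pi4]$ for $s=1,\dots,m$. For $x\in X$, the real form
\[
\ell_x(z)=\prod_{s=1}^m\frac1n\sum_{t=0}^{n-1}\Big(\frac{z_0+\mathrm iz_s}{x_0+\mathrm ix_s}\Big)^t\Big(\frac{z_0-\mathrm iz_s}{x_0-\mathrm ix_s}\Big)^{n-1-t}
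\]
equals $1$ at $x$ and vanishes on the rest of $X$. It satisfies $|\ell_x(z)|\le e^{Cn\theta(z,x)}$. Let $n'=\lfloor d/4\rfloor$ and $B_x=\ell_x^{j+1}K_x^{n'}$. By \eqref{eq:peak}, $\|B_x\|\le e^{C\nu^2}$. So the jet of $K_x^{n'}B_x$ at $x$, whose constant term is $1$, has an inverse of norm at most $e^{C\nu^2}$. For $\nu\le cL$ this form has degree at most $3d/4$. By Lemma \ref{lem:loc}(b) there is $P_x$ with $\|P_x\|\le e^{C\nu^2}|y_x|$ such that $K_x^{n'}B_xP_x\in\cH_d$ has jet $y_x$ at $x$. Take $P=\sum_xK_x^{n'}B_xP_x$ and apply Lemma \ref{lem:loc}(c) with $B=C\nu^m$.
\end{proof}

\subsection{Proof of the lower bound}
Since $a>0$, it suffices to treat $1\le s\le c_0L^m$. Take $\bar y,q,f_\lambda$ from Lemma \ref{lem:model}, and put
\[
\nu=4(2s)^{1/m},\qquad j=q(q+1),\qquad\mu=e^{-C_4\nu^2},\qquad\lambda=\mu^{q+1},
\]
where $C_4\ge C_3$ is a large constant. Let $X$ be given by Lemma \ref{lem:interp}, so that $2sL^m\le\#X\le CsL^m$. The polynomial $f(u)=f_\lambda(u/\mu)$ equals $\bar y+O(\mu)$ coefficientwise.

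We first find $P\in\cH_d^k$ with $\|P\|^2\le CL^m$ and $Y_P(x)=j_0^jf$ for all $x\in X$. The form
\[
P_0(x)=\int_{y_0>0}(x\cdot y)^ddy\Big/\int_{y_0>0}y_0^d\,dy,
\]
with integrals over the hemisphere, has $\|P_0\|^2\le CL^m$. Replacing the first domain by $\{x\cdot y>0\}$ gives the constant $1$ on $S^m$. For $x\in S^+$ the two domains agree on fixed neighbourhoods of $\pm x$. So $P_0=1+O(e^{-cd})$ in $\mathcal C^j(S^+)$, and $e^{-cd}\le\mu$ if $c_0$ is small in terms of $C_4$. The jets of $\bar yP_0$ thus differ from the required ones by $O(\mu)$. Lemma \ref{lem:interp} corrects them by a term of squared norm at most $Ce^{C_3\nu^2}\mu^2\#X\le CL^m$. This gives $P$, and Lemma \ref{lem:loc}(c) gives $\sum_{x\in X}[P]_x^2\le C\#X$.

Consider the symmetric convex set
\[
\mathcal A=\Big\{h\in\cH_d^k:\ |Y_h(x)|\le\mu^{j+1}\text{ for all }x\in X,\quad\sum_{x\in X}[h]_x^2\le C\#X\Big\}.
\]
For a Kostlan map, the last condition has probability at least $1/2$. The others amount to $O(\#X)$ slabs, each of probability at least $c\mu^{j+1}$. By \eqref{eq:gci},
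\[
\P\{\psi\in P+\mathcal A\}\ge\tfrac12e^{-CL^m}(c\mu^{j+1})^{C\#X}\ge\exp(-Cs^{1+2/m}L^m).
\]

On this event, at least half of the points $x\in X$ have $[\psi]_x\le C$, with $C$ independent of $C_4$. At such a point, $\psi\circ\varphi_x-f$ has $j$-jet at $0$ of size at most $\mu^{j+1}$ and bounded derivatives of order $j+1$ on $\D$. By Taylor's formula, for $C_4$ large,
\[
\|\psi\circ\varphi_x(\mu\,\cdot)-f_\lambda\|_{\mathcal C^{r+1}(\D)}\le C\mu^{j+1}\le\lambda^q .
\]
The disks $\varphi_x(\mu\D)$ are disjoint, because $\mu\nu$ is small. By Lemma \ref{lem:model}, each of the selected disks meets $Z_d$ in a union of components with $b_*\ge1$. Hence $b_*(Z_d)\ge\#X/2\ge sL^m$, which proves \eqref{eq:low}.\qed

\appendix
\section{An integrability lemma}

\begin{lemma}\label{lem:int}
Let $\cR$ be a semialgebraic submanifold of a Euclidean space and $h>0$ a semialgebraic function on it. There are $\gamma\in(0,1]$ and $C$ such that $h^{-\gamma}(1+|y|)^{-C}$ is integrable on $\cR$.
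\end{lemma}

\begin{proof}
Up to a null set, $\cR$ is a finite union of semialgebraic graphs of bounded slope over open subsets of coordinate subspaces. On each of them, with coordinates $y'$, the function $h$ satisfies a polynomial equation $\sum_ja_j(y')h^j=0$. Since $h>0$, we may assume $a_0\not\equiv0$. Then $h\ge c|a_0(y')|(1+|y'|)^{-C}$. After a linear change of coordinates, $a_0$ is a constant times a polynomial that is monic in one variable. So, if $\gamma\deg a_0<1$, the integrals of $|a_0|^{-\gamma}$ over unit cubes are uniformly bounded. Sum over the cubes.
\end{proof}

\end{document}
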